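# Mackey-type point realization for groups of diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Mackey's point realization theorem holds for every closed subgroup of the group of $C^\infty$-diffeomorphisms of a manifold. Any continuous action of such a group on a commutative von Neumann algebra comes from a continuous action on a locally compact space with a quasi-invariant Radon measure. No invariant measure is assumed. We also prove that the theorem fails for the group of $C^r$-diffeomorphisms of a closed manifold whenever $1\le r<\infty$, even for measure-preserving actions.

**Contents**

1. Introduction
2. Averaging on locally subexponential groups
3. Groups of diffeomorphisms are locally subexponential
4. From actions on von Neumann algebras to actions on points
5. Diffeomorphisms of finite differentiability
6. References

## 1. Introduction

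In 1932, von Neumann [1932] proved that an automorphism of the measure algebra of a standard probability space is induced by a map of points. Pavlov [2022] turned results of this kind into an equivalence of categories: commutative von Neumann algebras are dual to compact strictly localizable enhanced measurable spaces. His construction obtains points from a Gelfand spectrum and uses the compactness of Radon measures to compare the spectrum with any other model.

If a topological group $G$ acts on a commutative von Neumann algebra, this duality assigns a map of points to each $g\in G$. The group law, however, holds only modulo negligible sets that depend on the group elements. Mackey [1962] showed that for second countable locally compact groups one can find a true action on points, known as a *spatial model*. A Polish group has the *Mackey property* if each of its continuous measure-preserving actions on the algebra of a standard probability space has a spatial model.

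Glasner–Tsirelson–Weiss [2005.a] discovered that this property can fail, and it became a problem to decide which groups have it. Glasner–Weiss [2005.b] established it for closed subgroups of $S_\infty$. Kwiatkowska–Solecki [2011] extended both positive results to Polish groups of isometries of locally compact separable metric spaces. Moore–Solecki [2012] refuted it for the group of continuous maps from an uncountable compact metric space to the circle. The version without an invariant measure is studied by Avraham-Re'em–Peterzil [2026] as the nonsingular Borel lifting problem. To our knowledge, the case of diffeomorphism groups has remained open; see Moore–Solecki [2012] and Avraham-Re'em–Roy [2024].

The following two theorems settle that case.

**Theorem 1.1.** Let $M$ be a smooth manifold and $G$ a closed subgroup of $\mathrm{Diff}^\infty(M)$. Suppose $G$ acts continuously on a commutative von Neumann algebra $A$. Then there are

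- a locally compact Hausdorff space $K$ with a jointly continuous action of $G$,
- a quasi-invariant Radon measure $\nu$ on $K$,
- a $G$-equivariant isomorphism $L^\infty(K,\nu)\to A$.

The space $K$ can be chosen compact if $A$ is σ-finite, and compact metrizable if $A$ has a separable predual. In particular, $G$ has the Mackey property.

*Proof.* Apply Theorem 3.4, Lemma 2.3, and Theorem 4.4. ∎

**Theorem 1.2.** Let $M$ be a closed manifold of positive dimension and let $r\ge1$ be an integer. Then $\mathrm{Diff}^r(M)$ does not have the Mackey property.

*Proof.* Apply Propositions 5.1 and 5.4. ∎

The group in Theorem 1.1 need not be a Lie group in any sense, and $M$ need not be compact or connected. The theorem therefore covers the following groups.

- Groups of diffeomorphisms preserving a volume form, a symplectic form, a contact structure, or a foliation.
- The groups $C^\infty(N,L)$ for a Lie group $L$, including loop groups. They act on $N\times L$.
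- Countable products of groups covered by the theorem. They act on disjoint unions.
- Additive groups of nuclear Fréchet spaces. These embed in $C^\infty(S^1,\mathbf R)^{\mathbf N}$ by Kōmura–Kōmura [1966].
- The groups treated by Mackey, Glasner–Weiss, and Kwiatkowska–Solecki.

For the last item, use the characterization in [2011] and the Gleason–Yamabe theorem. They give closed subgroups $H_i$ shrinking to the identity, each normal in an open subgroup with a Lie quotient. The group then embeds in $\mathrm{Diff}^\infty(\coprod_i G/H_i)$. In each item the embedded subgroup is Polish, hence closed.

We obtain $K$ as a Gelfand spectrum with a Radon measure, as in Pavlov's duality. The spectrum of $A$ itself is unsuitable, because $G$ does not in general act continuously on it. We use instead the subalgebra of elements with norm-continuous orbits, as in [2005.a]. The difficulty is to show that this subalgebra is dense. For locally compact groups one averages over a Haar measure. Our main contribution is a replacement for Haar measure that is built by counting alone and is therefore available for all subgroups.

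### Structure of the paper

Section 2 introduces a growth condition on topological groups and constructs averages that are Lipschitz under left translation. Section 3 verifies the condition for $\mathrm{Diff}^\infty(M)$. Section 4 constructs spatial models. Section 5, which is independent of the others, gives the counterexamples.

### Prerequisites

Besides standard functional analysis, we use the entropy estimate in Lemma 3.3, the facts about Gaussian spaces listed in Section 5, and the following two results.

- **Duality** (Pavlov [2022, Theorem 1.1]). The functor $L^\infty$ is a contravariant equivalence from compact strictly localizable enhanced measurable spaces to commutative von Neumann algebras. Morphisms of spaces are measurable maps under which negligible sets have negligible preimages. Two maps are identified if they give the same preimages modulo negligible sets. Radon measure spaces belong to this category.
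- **A necessary condition** (Glasner–Tsirelson–Weiss [2005.a, Theorem 2.2]). If a continuous measure-preserving action of a Polish group on the algebra of a standard probability space has a spatial model, then its $G$-continuous elements are dense in $L^2$.

### Conventions

Manifolds are Hausdorff and second countable. They may have a boundary, and their components may have different finite dimensions. The Polish group $\mathrm{Diff}^r(M)$ has the topology of locally uniform convergence of $g$ and $g^{-1}$ with their derivatives up to order $r$.

An action $\alpha$ of $G$ on a von Neumann algebra $A$ is *continuous* if $g\mapsto g\cdot\omega=\omega\circ\alpha_g^{-1}$ is norm continuous for each normal functional $\omega$. An element $a\in A$ is *$G$-continuous* if $\|\alpha_g(a)-a\|\to0$ as $g\to1$. Such elements form an invariant unital C\*-subalgebra $A^{\mathrm c}$.

When $A$ has a separable predual, a *spatial model* is a Borel action on a standard Borel space with a quasi-invariant probability measure whose $L^\infty$ is equivariantly isomorphic to $A$.

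For a subset $W$ of a group, $W^R$ is the set of products of $R$ elements of $W$, and $W^0=\{1\}$. A *length function* is a map $\rho\colon G\to[0,\infty)$ with $\rho(1)=0$, $\rho(g^{-1})=\rho(g)$, and $\rho(gh)\le\rho(g)+\rho(h)$. Hilbert spaces carrying representations are real.

### Future directions

We do not know whether the condition of Section 2 is necessary. More precisely, must a Polish group with the Mackey property that embeds in the group of measure-preserving transformations of $[0,1]$ be locally subexponential?

### Acknowledgments

Several ingredients come from elsewhere. Counting small translates goes back to Haar [1933]. The exchange argument in Proposition 2.5 is related to the construction of Haar measure by matchings and to the Følner condition of Schneider–Thom [2018]. Mityagin [1961] characterized nuclear spaces by metric entropy, which suggested Definition 2.2. Lemma 2.6 is a Hilbert space form of a result of de Leeuw–Glicksberg [1965]. Section 4 uses the extension of Maharam [1964]. Section 5 was suggested by the Gaussian example of Moore–Solecki [2012].

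The closest earlier substitutes for Haar measure are Shavgulidze's [1988] quasi-invariant measures on full diffeomorphism groups, which Shimomura [2001] used to construct smooth vectors. We do not use these measures.

## 2. Averaging on locally subexponential groups

The goal of this section is Theorem 2.7, which plays the role of convolution with a Lipschitz bump function.

### Towers of neighborhoods

**Definition 2.1.** Let $B$ be a symmetric subset of a group $G$ with $1\in B$. A set $N\subset G$ is *$B$-separated* if $x^{-1}y\notin B$ for all distinct $x,y\in N$. For $S\subset G$, let $n_B(S)$ be the supremum of the cardinalities of finite $B$-separated subsets of $S$.

The function $n_B$ is monotone, subadditive, and invariant under left translations. If $n_B(S)$ is finite, then a maximal separated subset shows that $S$ is covered by $n_B(S)$ left translates of $B$.

**Definition 2.2.** A *tower* in a topological group consists of symmetric neighborhoods of the identity $(B_j)_{j\ge0}$ and $(W_j)_{j\ge1}$, together with integers $R_j\ge1$, such that for all $j\ge1$
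$$B_j^2\subset B_{j-1},\qquad W_j^{R_j}\subset B_j,\qquad n_{W_{j+1}}\bigl(W_j^{R_j}\bigr)\le2^{R_j-1}.$$
The group is *locally subexponential* if for every neighborhood $U$ of the identity there is a tower with $B_0\subset U$.

The sets $B_j$ need not form a base of neighborhoods, and the sets $W_j$ need not decrease.

**Lemma 2.3.** Every subgroup $H$ of a locally subexponential group is locally subexponential.

*Proof.* Intersect the sets of a tower with $H$. We have $(W_j\cap H)^{R_j}\subset W_j^{R_j}\cap H$. A subset of $H$ is $(W_{j+1}\cap H)$-separated if and only if it is $W_{j+1}$-separated. Thus all three conditions are inherited. ∎

The next result gives a doubling constant that does not depend on the scale $J$ at which we count.

**Proposition 2.4.** Given a tower and $J\ge1$, there is a nonempty set $S\subset G$ such that
$$W_1S\subset B_0,\qquad n_{B_J}(W_1S)\le2\,n_{B_J}(S)<\infty.$$

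*Proof.* Write $n=n_{B_J}$. By descending induction on $j=J+1,\dots,1$, we construct nonempty sets $S_j$ such that
$$W_jS_j\subset B_{j-1},\qquad n(W_jS_j)\le2n(S_j)<\infty.$$
Take $S_{J+1}=\{1\}$. This works because $W_{J+1}^2\subset B_{J+1}^2\subset B_J$, so $n(W_{J+1})=1$.

Given $S_{j+1}$, put $a_r=n(W_j^rS_{j+1})$ for $0\le r\le R_j$. The set $W_j^{R_j}$ is covered by at most $2^{R_j-1}$ left translates of $W_{j+1}$. Therefore
$$a_{R_j}\le2^{R_j-1}\,n(W_{j+1}S_{j+1})\le2^{R_j}a_0<\infty.$$
Hence $a_{r+1}\le2a_r$ for some $r<R_j$. Set $S_j=W_j^rS_{j+1}$. Since $S_{j+1}\subset B_j$, we have $W_jS_j\subset B_jB_j\subset B_{j-1}$. Finally, take $S=S_1$. ∎

### A substitute for Haar measure

For $\varphi\colon G\to[0,1]$, write $\operatorname{osc}_B\varphi=\sup_{x\in G,\,b\in B}|\varphi(xb)-\varphi(x)|$.

**Proposition 2.5.** Fix a tower and a length function $\rho$ with $\{\rho<1\}\subset W_1$. For every $J\ge2$ there is a finitely supported probability measure $m_J$ on $B_0$ such that
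$$\sum_xm_J(x)\bigl(\varphi(hx)-\varphi(x)\bigr)\le4\rho(h)+\operatorname{osc}_{B_J}\varphi+\frac2J$$
for all $h\in G$ and all $\varphi\colon G\to[0,1]$.

*Proof.* Write $B=B_J$ and $n=n_B$, and take $S$ from Proposition 2.4. Define
$$w(x)=\max\Bigl(0,\ 1-\inf_{s\in S}\rho(xs^{-1})\Bigr).$$
Then $0\le w\le1$, $w=1$ on $S$, $w=0$ outside $W_1S$, and $|w(hx)-w(x)|\le\rho(h)$.

For a finite set $N$, put $w(N)=\sum_{x\in N}w(x)$. Let $I$ be the supremum of $w(N)$ over finite $B$-separated sets. We have $1\le n(S)\le I\le n(W_1S)<\infty$. Choose a $B$-separated set $N\subset W_1S$ with $w(N)\ge I-1/J$. Then
$$w(N)\ge I/2\ge1/2,\qquad |N|\le2n(S)\le4w(N).\tag{1}$$

For any $Y\subset G$, the sets $hN\cap Y$ and $N\setminus YB$ are disjoint, and their union is $B$-separated. Its weight is thus at most $I$, which gives
$$w(hN\cap Y)\le w(N\cap YB)+1/J.$$
Put $\theta=\operatorname{osc}_B\varphi$ and take $Y=\{\varphi>t\}$, so that $YB\subset\{\varphi>t-\theta\}$. Integrating over $t\in[0,1]$ yields
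$$\sum_{x\in N}w(hx)\varphi(hx)\le\sum_{x\in N}w(x)\bigl(\varphi(x)+\theta\bigr)+\frac1J.$$
Replacing $w(hx)$ by $w(x)$ changes the left side by at most $\rho(h)|N|$. By (1), the measure $m_J(x)=w(x)/w(N)$ on $N$ has the required property. ∎

### Averaging of vectors

The oscillation term need not tend to zero for a continuous function, because the $B_j$ need not shrink to the identity. For matrix coefficients, this can be repaired by changing the vector.

**Lemma 2.6.** Fix a tower in $G$, an orthogonal representation $\pi$ of $G$, and a vector $\xi$. The closed convex hull of $\pi(B_0)\xi$ contains a vector $\xi'$ with
$$\lim_{j\to\infty}\ \sup_{b\in B_j}\|\pi(b)\xi'-\xi'\|=0.$$

*Proof.* Let $C_j$ be the closed convex hull of $\pi(B_j)\xi$, and let $\xi_j$ be its element of least norm. Then
$$\|y-\xi_j\|^2\le\|y\|^2-\|\xi_j\|^2\qquad\text{for all }y\in C_j.\tag{2}$$
The sets $C_j$ decrease, so $\|\xi_j\|$ increases to a limit $L\le\|\xi\|$. By (2), the $\xi_j$ converge to a vector $\xi'\in\bigcap_jC_j$ of norm $L$. For $b\in B_{j+1}$ we have $\pi(b)\xi'\in\pi(b)C_{j+1}\subset C_j$. Applying (2) to $\xi'$ and $\pi(b)\xi'$ gives
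$$\|\pi(b)\xi'-\xi'\|\le2\bigl(L^2-\|\xi_j\|^2\bigr)^{1/2}.\qquad∎$$

**Theorem 2.7.** Let $\pi$ be a strongly continuous orthogonal representation of a metrizable locally subexponential group $G$. Let $C$ be a closed convex invariant set of vectors with $C=-C$. For every $\xi\in C$ and $\varepsilon>0$ there are $\eta\in C$ and a continuous length function $\rho$ such that $\|\eta-\xi\|\le\varepsilon$ and
$$\pi(h)\eta-\eta\in8\rho(h)\,C\qquad\text{for all }h\in G.$$

*Proof.* Choose a tower such that $\|\pi(g)\xi-\xi\|\le\varepsilon/2$ for $g\in B_0$. Let $\rho$ be a large multiple of the distance to $1$ in a compatible left-invariant metric, so that $\{\rho<1\}\subset W_1$.

Take $\xi'$ from Lemma 2.6. Then $\xi'\in C$ and $\|\xi'-\xi\|\le\varepsilon/2$. With $m_J$ from Proposition 2.5, put
$$\eta_J=\sum_xm_J(x)\,\pi(x)\xi'.$$
These vectors belong to $C$ and lie within $\varepsilon$ of $\xi$. The same holds for the weak limit $\eta$ of a subsequence.

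Let $\zeta$ satisfy $|\langle y,\zeta\rangle|\le1$ for all $y\in C$. The function $\varphi(x)=\bigl(1+\langle\pi(x)\xi',\zeta\rangle\bigr)/2$ takes values in $[0,1]$, and $\operatorname{osc}_{B_J}\varphi\to0$ by the choice of $\xi'$. Passing to the limit in Proposition 2.5 gives
$$\langle\pi(h)\eta-\eta,\zeta\rangle\le8\rho(h).$$
The bipolar theorem finishes the proof. ∎

## 3. Groups of diffeomorphisms are locally subexponential

We now construct towers in $\mathrm{Diff}^\infty(M)$. The sets $B_j$ are small $C^k$-balls for a fixed $k$. The set $W_j$ controls many more derivatives, but allows oscillations at a frequency $\lambda_j$ that grows rapidly with $j$.

### Rescaled neighborhoods

Fix a finite family of charts of $M$, each parametrized by a whole Euclidean space or a closed half-space bounded by a hyperplane through the origin. In each chart, let $D_r$ be the set of points of norm at most $r$. We use the same letter for a diffeomorphism and its expression in a chart. Derivatives $D^iu$ are measured by their norms as multilinear maps.

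**Definition 3.1.** For $m\ge1$, $\lambda\ge1$, and a smooth map $u$ on $D_r$, set
$$\|u\|_{m,\lambda,r}=\max_{0\le i\le m}\ \lambda^{1-i}\sup_{D_r}\|D^iu\|.$$
Let $E(m,\lambda,r,\varepsilon)$ be the set of $g\in\mathrm{Diff}^\infty(M)$ such that, for each of the fixed charts, both $g$ and $g^{-1}$ map $D_r$ into that chart and
$$\|g^{\pm1}-\mathrm{id}\|_{m,\lambda,r}\le\varepsilon.$$

These are symmetric neighborhoods of the identity. Every neighborhood of the identity contains $E(k,1,1,\varepsilon)$ for some finite family of charts, some $k\ge1$, and some $\varepsilon>0$.

**Lemma 3.2.** Put $c_m=(2m)^m$. If $c_mR\varepsilon\le r-r'\le1$, then
$$E(m,\lambda,r,\varepsilon)^R\subset E(m,\lambda,r',c_mR\varepsilon).$$

*Proof.* Work in one chart. Suppose that $\|f-\mathrm{id}\|_{m,\lambda,r'}\le r-r'$ and $g\in E(m,\lambda,r,\varepsilon)$. Then $f(D_{r'})\subset D_r$, and $\|D^lf\|\le2\lambda^{l-1}$ on $D_{r'}$ for $1\le l\le m$.

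For $1\le i\le m$, the Faà di Bruno formula writes $D^i\bigl((g-\mathrm{id})\circ f\bigr)$ as a sum over partitions of an $i$-element set. There are at most $m^m$ terms. A partition with $b$ blocks contributes at most
$$\varepsilon\lambda^{b-1}\cdot2^b\lambda^{i-b}\le2^m\varepsilon\lambda^{i-1}.$$
The case $i=0$ is immediate, so $\|(g-\mathrm{id})\circ f\|_{m,\lambda,r'}\le c_m\varepsilon$. Now use
$$g\circ f-\mathrm{id}=(f-\mathrm{id})+(g-\mathrm{id})\circ f$$
and induct on the number of factors. The inverse of a product is a product of the same kind and obeys the same bound. ∎

**Lemma 3.3.** For all $n\ge0$ and $m\ge1$ there is a constant $C$ with the following properties, for every $r\in[2,3]$ and every chart of dimension at most $n$. All maps take values in the Euclidean space of the chart.

1. For $\mu\ge1$ and $u$ smooth on $D_r$,
$$\|u\|_{m,\mu,r}\le C\mu\Bigl(\sup_{D_r}\|u\|+\mu^{-m}\sup_{D_r}\|D^mu\|\Bigr).$$
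2. For $0<\tau\le L$, the smooth maps on $D_r$ whose derivatives of orders $0,\dots,m$ are bounded by $L$ can be partitioned into at most $\exp\bigl(C(L/\tau)^{n/m}\bigr)$ classes of diameter at most $\tau$ in the uniform norm.

*Proof.* On $D_1$, Taylor's formula and the equivalence of norms on polynomials of degree less than $m$ bound all derivatives of order at most $m$ by $C(\sup\|u\|+\sup\|D^mu\|)$. By convexity, every point of $D_r$ lies in a translate of $D_{1/\mu}$ contained in $D_r$. Rescaling gives the first claim.

The second claim is the Kolmogorov–Tikhomirov entropy bound [1959]. See [1996, Theorem 2.7.1] for bounded convex domains. We apply it to each coordinate after rescaling $D_r$ to $D_1$. ∎

### Construction of towers

**Theorem 3.4.** The group $\mathrm{Diff}^\infty(M)$ is locally subexponential.

*Proof.* Given a neighborhood $U$ of the identity, choose charts, $k\ge1$, and $0<\varepsilon_0\le1/4$ with $E(k,1,1,\varepsilon_0)\subset U$. Put
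$$B_j=E\bigl(k,\ 1,\ 2-2^{-j},\ \varepsilon_0(2c_k)^{-j}\bigr).$$
Then $B_0\subset U$. Lemma 3.2 gives $B_j^2\subset B_{j-1}$, because $\varepsilon_0(2c_k)^{1-j}\le2^{-j}$.

Let $n$ be the largest dimension of the chosen charts, and set
$$b=2n+1,\qquad a=b+k+1,\qquad m=2a+2.$$
Let $\lambda_1$ be a large integer and define
$$\lambda_{j+1}=\lambda_j^2,\qquad r_j=2+2^{-j},\qquad R_j=\lambda_j^b,\qquad W_j=E\bigl(m,\lambda_j,r_j,\lambda_j^{-a}\bigr).$$
Since $\lambda_j\ge\lambda_1^j$, for all sufficiently large $\lambda_1$ we have
$$2c_m\lambda_j^{-2}\le\varepsilon_0(2c_k)^{-j}\le2^{-j-2}\qquad\text{for every }j\ge1.\tag{3}$$
Two further lower bounds on $\lambda_1$, both independent of $j$, appear below.

Fix $j$ and write $\lambda=\lambda_j$. Put $r'=(r_j+r_{j+1})/2$ and $\delta=2c_m\lambda^{-k-1}$. By (3), we have $\delta\le2^{-j-2}=r_j-r'=r'-r_{j+1}$. Lemma 3.2 therefore gives
$$W_j^{2R_j}\subset E(m,\lambda,r',\delta).\tag{4}$$
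For $g$ in the right side, the derivatives of $g^{\pm1}-\mathrm{id}$ of order at most $k$ are bounded on $D_{r'}$ by $\delta\lambda^{k-1}=2c_m\lambda^{-2}$. Thus (3) implies $W_j^{R_j}\subset B_j$.

It remains to bound the size of $W_{j+1}$-separated subsets of $W_j^{R_j}$. By (4), for $x\in W_j^{R_j}$ all derivatives of $x-\mathrm{id}$ of order at most $m$ are bounded by $L=\lambda^{m-1}$. Apply Lemma 3.3(2) on $D_{r_{j+1}}$ in each chart, with $\tau=\lambda^{-m-1}$. This partitions $W_j^{R_j}$ into at most $\exp(C'\lambda^{2n})$ classes, where $C'$ depends only on $m$, $n$, and the number of charts. For large $\lambda_1$, this number is at most $2^{R_j-1}$, because $R_j=\lambda^{2n+1}$.

Let $x$ and $y$ belong to the same class. We claim that $x^{-1}y\in W_{j+1}$. In any of the charts, put $u=x^{-1}y-\mathrm{id}$ on $D_{r_{j+1}}$. By (4), both $x$ and $y$ map $D_{r_{j+1}}$ into the convex set $D_{r'}$, on which $x^{-1}$ is $2$-Lipschitz. Hence
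$$\|u(p)\|=\|x^{-1}(y(p))-x^{-1}(x(p))\|\le2\tau.$$
Also $x^{-1}y\in W_j^{2R_j}$, so $\|D^mu\|\le\lambda^{m-1}$. Lemma 3.3(1) with $\mu=\lambda^2$ now gives
$$\|u\|_{m,\lambda_{j+1},r_{j+1}}\le C\lambda^2\bigl(2\lambda^{-m-1}+\lambda^{-m-1}\bigr)=3C\lambda^{-2a-1}\le\lambda_{j+1}^{-a},$$
provided that $\lambda_1\ge3C$. Exchanging $x$ and $y$ gives the same bound for the inverse, which proves the claim.

A $W_{j+1}$-separated set thus meets each class at most once, so $n_{W_{j+1}}(W_j^{R_j})\le2^{R_j-1}$. ∎

## 4. From actions on von Neumann algebras to actions on points

Throughout this section, $G$ is a locally subexponential Polish group with a continuous action $\alpha$ on a commutative von Neumann algebra $A$. We first show that $A^{\mathrm c}$ is dense and then pass to its spectrum.

### Density of continuous elements

In this subsection, assume that $A$ has a faithful normal state $\mu$. By the duality, $A=L^\infty(X,\mu)$ for a space $X$ on which each $\alpha_g$ has the form $u\mapsto u\circ T_g$. We do not assume that the maps $T_g$ obey the group law pointwise.

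Identify normal functionals with their densities in $L^1(\mu)$, and put $\Delta_g=g\cdot1$. Then $\Delta_g>0$ almost everywhere, and for nonnegative $u$ and integrable $\omega$ we have
$$\int(u\circ T_g)\,\Delta_g\,d\mu=\int u\,d\mu,\qquad g\cdot\omega=(\omega\circ T_g)\,\Delta_g.\tag{5}$$

**Definition 4.1.** The *Maharam representation* acts on $H=L^2\bigl(X\times(0,\infty),\,d\mu\,dt\bigr)$ by
$$(\pi(g)f)(x,t)=f\bigl(T_gx,\ t/\Delta_g(x)\bigr).$$
For $f\in H$, define a function $Qf\colon X\to[0,\infty]$ by
$$(Qf)(x)=\int_0^\infty|f(x,t)|\,\frac{dt}t.$$

**Lemma 4.2.** The first formula defines a strongly continuous orthogonal representation, and $Q(\pi(g)f)=(Qf)\circ T_g$.

*Proof.* Take representatives that are measurable for the product σ-algebra. Substitution in $t$ and (5) show that $\pi(g)$ is a well-defined linear isometry. The same substitution gives the formula for $Q$.

For $0\le\omega\in L^1(\mu)$, let $\gamma_\omega$ be the indicator function of $\{(x,t)\mid t<\omega(x)\}$. These functions span a dense subspace of $H$, and
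$$\pi(g)\gamma_\omega=\gamma_{g\cdot\omega},\qquad\|\gamma_\omega-\gamma_{\omega'}\|_2^2=\|\omega-\omega'\|_1.$$
The first identity gives the group law. The second then gives strong continuity. ∎

**Proposition 4.3.** The algebra $A^{\mathrm c}$ is dense in $L^2(\mu)$.

*Proof.* Fix a measurable set $Y\subset X$ and $\varepsilon>0$. In $H\oplus H$, consider
$$C=\{(f,f')\mid Qf+Qf'\le1\text{ almost everywhere}\}.$$
This set is convex and symmetric. It is closed by Fatou's lemma and invariant by Lemma 4.2. It contains
$$\xi=\bigl(1_{Y\times[1,e]},\ 1_{(X\setminus Y)\times[1,e]}\bigr),$$
because $\int_1^e dt/t=1$.

Take $\eta=(f,f')\in C$ and $\rho$ from Theorem 2.7, and put $u=Qf$. Then $0\le u\le1$, and
$$|\alpha_h(u)-u|\le Q(\pi(h)f-f)\le8\rho(h).$$
Thus $u\in A^{\mathrm c}$.

Put $v=\int_1^ef(\cdot,t)\,dt/t$ and $v'=\int_1^ef'(\cdot,t)\,dt/t$. Since $\|\eta-\xi\|\le\varepsilon$, the Cauchy–Schwarz inequality shows that both $v$ and $1-v'$ lie within $\varepsilon$ of $1_Y$ in $L^2(\mu)$. Moreover,
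$$v\le u\le1-Qf'\le1-v'.$$
Hence $\|u-1_Y\|_2\le2\varepsilon$. Indicator functions span a dense subspace, so we are done. ∎

### The spatial model

**Theorem 4.4.** The conclusions of Theorem 1.1 hold for every locally subexponential Polish group.

*Proof.* First suppose that $A$ has a faithful normal state $\mu$. Let $D\subset A^{\mathrm c}$ be an invariant unital C\*-subalgebra that is dense in $L^2(\mu)$. By Proposition 4.3, we can take $D=A^{\mathrm c}$. If $A$ has a separable predual, we instead generate $D$ by the orbits of a countable $L^2$-dense subset of $A^{\mathrm c}$. These orbits are norm separable, so $D$ is separable.

Let $K$ be the Gelfand spectrum of $D$, and let $\nu$ be the Radon measure representing $\mu|_D$. The space $K$ is compact, and it is metrizable if $D$ is separable. The induced action of $G$ on $K$ is jointly continuous, because all elements of $D$ are $G$-continuous.

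The isomorphism $C(K)\to D$ extends to a unitary $L^2(\nu)\to L^2(\mu)$. This unitary conjugates the maximal abelian algebra $C(K)''=L^\infty(\nu)$ onto $D''\subset A$. Since $A$ is abelian, $D''=A$. We obtain an isomorphism $\Phi\colon L^\infty(\nu)\to A$ extending the map $C(K)\to D$.

For $g\in G$, the state $\mu\circ\alpha_g^{-1}\circ\Phi$ is faithful and normal, so it is given by a Radon measure equivalent to $\nu$. On $C(K)$ it agrees with the pushforward $g_*\nu$. Hence $\nu$ is quasi-invariant. The normal automorphisms $f\mapsto f\circ g^{-1}$ and $\Phi^{-1}\alpha_g\Phi$ agree on $C(K)$, so they coincide. Thus $\Phi$ is equivariant.

Now let $A$ be arbitrary, and let $(g_i)_{i\ge1}$ be dense in $G$. For a normal state $\omega$, consider the support of $\sum_i2^{-i}g_i\cdot\omega$. By norm continuity, it is the supremum of the supports of all $g\cdot\omega$. It is therefore an invariant σ-finite projection, and it lies below any invariant projection supporting $\omega$. Zorn's lemma now decomposes $A$ into a product of invariant σ-finite algebras. Take the disjoint union of their models. ∎

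**Remark 4.5.** Suppose $A$ was presented as $L^\infty(X)$ for a compact strictly localizable enhanced measurable space $X$. Since $(K,\nu)$ is a Radon measure space, the duality turns $\Phi$ into an isomorphism $X\to K$ that intertwines the two actions in Pavlov's category. Thus, for the groups in Theorem 1.1, every continuous action by equivalence classes of maps is isomorphic to an action by homeomorphisms.

## 5. Diffeomorphisms of finite differentiability

A small $C^r$-neighborhood of the identity contains maps whose derivatives of order $r$ oscillate arbitrarily fast. We show that such maps act as noise on a suitable Gaussian space, which rules out a spatial model.

### An obstruction for Gaussian actions

A real separable Hilbert space $H$ determines a standard probability space generated by centered jointly Gaussian variables $Z(\xi)$ with covariance $\langle\xi,\xi'\rangle$. Each contraction $T$ of $H$ has a second quantization $\Gamma(T)$, which is a positivity-preserving contraction of $L^2$. We use the following standard facts; see Simon [1974, Chapter I].

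- The map $\Gamma$ preserves products and adjoints, and it is continuous for the weak operator topologies.
- If $T$ is orthogonal, then $\Gamma(T)$ restricts to a measure-preserving automorphism of $L^\infty$.
- If $P$ is an orthogonal projection, then $\Gamma(P)$ is the conditional expectation given the variables $Z(\xi)$ with $\xi\in PH$.
- If $\|T\|<1$, then $\langle\Gamma(T)p,q\rangle>0$ for all nonzero $p,q\ge0$ in $L^2$.

A strongly continuous orthogonal representation $\pi$ therefore gives a continuous measure-preserving action $\Gamma\circ\pi$.

**Proposition 5.1.** Let $\pi$ be a strongly continuous orthogonal representation of a Polish group $G$ on $H$, and let $P\ne0$ be an orthogonal projection. Suppose every neighborhood of the identity contains a sequence $g_N$ such that $\pi(g_N)$ converges weakly to an operator $T$ with
$$TP=PT,\qquad\|TP\|<1.$$
Then $\Gamma\circ\pi$ has no spatial model.

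*Proof.* Let $F$ be a real $G$-continuous function, and put $F_1=\Gamma(P)F$. Given $\varepsilon>0$, choose a neighborhood on which $\|\Gamma(\pi(g))F-F\|_\infty\le\varepsilon$. Take $g_N$ and $T$ as in the hypothesis.

For bounded $p,q\ge0$ we have
$$\bigl|\langle\Gamma(T)(Fp),q\rangle-\langle\Gamma(T)p,Fq\rangle\bigr|\le\varepsilon\,\langle\Gamma(T)p,q\rangle.\tag{6}$$
Indeed, this holds with $\pi(g_N)$ in place of $T$, because $\Gamma(\pi(g_N))$ is multiplicative. It then passes to the limit.

Fix $s\in\mathbf R$. Let $p$ and $q$ be the indicator functions of $\{F_1\ge s+2\varepsilon\}$ and $\{F_1\le s\}$, and put $\kappa=\langle\Gamma(T)p,q\rangle$. The conditional expectation $\Gamma(P)$ fixes $p$ and $q$ and commutes with $\Gamma(T)$. We may therefore replace $F$ by $F_1$ in (6). The first inner product is then at least $(s+2\varepsilon)\kappa$, and the second is at most $s\kappa$. Hence $2\varepsilon\kappa\le\varepsilon\kappa$, so $\kappa=0$.

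On the other hand, $\kappa=\langle\Gamma(TP)p,q\rangle$ and $\|TP\|<1$. Thus $p=0$ or $q=0$. Since $s$ and $\varepsilon$ are arbitrary, $F_1$ is constant.

It follows that every $G$-continuous function is orthogonal to $Z(\xi)$ for all $\xi\in PH$. These functions are therefore not dense in $L^2$, and the necessary condition of Glasner–Tsirelson–Weiss fails. ∎

### Representations on jets

Fix a closed manifold $M$ of dimension $n\ge1$ and an integer $r\ge1$.

**Definition 5.2.** If $r=1$, put $Y=M$. If $r\ge2$, let $Y$ be the manifold of $r$-jets at $0$ of curves $\mathbf R\to M$. Each $g\in\mathrm{Diff}^r(M)$ induces a homeomorphism $\tilde g$ of $Y$. Let $\pi$ be the resulting representation on the real Hilbert space $H$ of square-integrable half-densities on $Y$.

**Lemma 5.3.** The representation $\pi$ is well defined and strongly continuous. In coordinates,
$$\pi(g^{-1})f=(f\circ\tilde g)\,|\det Dg|^{d/2},$$
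where $d=1$ if $r=1$ and $d=r+1$ otherwise.

*Proof.* For $r=1$, the formula is the usual change of variables.

For $r\ge2$, use as coordinates the derivatives $(x,v_1,\dots,v_r)$ of a curve at $0$. The map $\tilde g$ sends $x$ to $g(x)$. It sends $v_i$ to $Dg(x)v_i$ plus a polynomial in $v_1,\dots,v_{i-1}$ whose coefficients are derivatives of $g$ at $x$ of orders $2,\dots,i$. Change variables successively in $v_r,\dots,v_1,x$. This shows that $\tilde g$ preserves the Lebesgue measure class and has Radon–Nikodym derivative $|\det Dg|^{r+1}$.

Finally, let $f$ be continuous and compactly supported in a chart, and let $g_N\to1$. Then $\pi(g_N^{-1})f\to f$ pointwise. All these vectors have the same norm, so the convergence holds in $H$. ∎

**Proposition 5.4.** The representation $\pi$ satisfies the hypothesis of Proposition 5.1.

*Proof.* Fix a chart $\mathbf R^n\subset M$ and a compactly supported smooth function $\chi\colon\mathbf R^n\to[0,1]$ that equals $1$ on the unit ball. Superscript $1$ denotes the first coordinate, and $e_1$ is the first basis vector. For small $c>0$ and integers $N\ge1$, put
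$$g_N(x)=x+cN^{-r}\chi(x)\cos\bigl(Nx^1-r\pi/2\bigr)\,e_1,$$
and extend $g_N$ by the identity outside the chart.

The $C^r$-norm of $g_N-\mathrm{id}$ is $O(c)$, uniformly in $N$. Given a neighborhood of the identity, we can therefore fix $c\in(0,1)$ so that all $g_N$ are diffeomorphisms and all $g_N^{-1}$ lie in that neighborhood.

We compute the weak limit $T$ of $\pi(g_N^{-1})$. Over the complement of the chart, all these operators are the identity. Over the chart, it suffices to test on continuous compactly supported functions. We use the elementary fact that
$$\int\Psi(y,Nx^1)\,dy\longrightarrow\int\frac1{2\pi}\int_0^{2\pi}\Psi(y,t)\,dt\,dy,$$
where $y$ denotes all coordinates on $Y$, and $\Psi$ is continuous, compactly supported in $y$, and $2\pi$-periodic in $t$.

Suppose $r=1$. Then $g_N\to\mathrm{id}$ uniformly, and $\det Dg_N=1+c\chi(x)\cos(Nx^1)+O(1/N)$. Thus $T$ is multiplication by
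$$\frac1{2\pi}\int_0^{2\pi}\bigl(1+c\chi(x)\cos t\bigr)^{1/2}\,dt.$$
On the unit ball, this is a positive constant smaller than $1$, by strict concavity. Let $P$ be multiplication by the indicator function of that ball.

Suppose $r\ge2$. Then $g_N\to\mathrm{id}$ in $C^{r-1}$, so $\det Dg_N\to1$ uniformly. The only term in $\tilde g_N$ that involves $D^rg_N$ is the term $D^rg_N(x)(v_1,\dots,v_1)$ in the last component. Hence, uniformly on compact sets,
$$\tilde g_N(x,v_1,\dots,v_r)=\bigl(x,v_1,\dots,v_{r-1},\ v_r+c\chi(x)\cos(Nx^1)\,(v_1^1)^re_1\bigr)+O(1/N).$$
It follows that
$$(Tf)(x,v)=\frac1{2\pi}\int_0^{2\pi}f\bigl(x,v_1,\dots,v_{r-1},\ v_r+c\chi(x)(\cos t)(v_1^1)^re_1\bigr)\,dt.$$
Take the Fourier transform in $v_r^1$, with dual variable $\sigma$. Then $T$ becomes multiplication by $J_0\bigl(c\chi(x)(v_1^1)^r\sigma\bigr)$, where
$$J_0(z)=\frac1{2\pi}\int_0^{2\pi}e^{iz\cos t}\,dt.$$
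The function $J_0$ is continuous, and $|J_0(z)|<1$ for real $z\ne0$. In the same variables, let $P$ be multiplication by the indicator function of
$$\{\,|x|\le1,\quad1\le|v_1^1|\le2,\quad1\le|\sigma|\le2\,\}.$$
This set is symmetric in $\sigma$, so $P$ is a nonzero projection of the real space $H$. It commutes with $T$, and
$$\|TP\|\le\max_{c\le|z|\le2^{r+1}c}|J_0(z)|<1.$$

In both cases $P$ does not depend on $c$, as required. ∎
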